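\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\begin{document}

\title{Uniform Globalization of Locally Compact Local Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A locally compact local group agrees with a topological group on a neighborhood whose size depends only on a doubling constant $K$. The loss is quasipolynomial in $K$, and is $\exp((\log K)^{2+o(1)})$ once products of length $C(\log\log K)^3$ exist.
\end{abstract}
\maketitle

\section{Introduction}

\noindent
We work with the {\em local groups\/} of van den Dries and Goldbring \cite{DG}. Such a local group is a Hausdorff space $G$ with a point $1$, a continuous inversion $G\to G$, and a continuous product on an open set $\Omega\subseteq G\times G$. The products $1x$, $x1$, $xx^{-1}$, $x^{-1}x$ always exist and have their usual values. Whenever $xy$, $yz$ and one of $(xy)z$, $x(yz)$ exist, so does the other, and the two agree. A longer product is {\em defined\/} if all its bracketings exist, and $A^m$ is defined if all products of $m$ elements of $A$ are. For a symmetric open neighborhood $U$ of $1$, the {\em restriction\/} $G|U$ keeps those products of two elements of $U$ that lie in $U$.

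The theorem of \cite{DG} says that a locally compact $G$ shares some restriction $G|U$ with a topological group. Shrinking is necessary, even for local Lie groups \cite{Olv}, and the proof gives no lower bound on the size of $U$. For discrete $G$ it allows $U=\{1\}$. So one is led to ask: {\em how much of a given compact neighborhood can be globalized?}

Call a compact symmetric neighborhood $A$ of $1$ a {\em $K$-approximate neighborhood\/} if $A^4$ is defined and $A^2\subseteq XA$ for a set $X\subseteq A^3$ with at most $K$ elements. We always take $K\ge16$. Our answer depends on $K$ alone.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $A$ be a $K$-approximate neighborhood in $G$ such that $A^m$ is defined, where $m\ge C(\log\log K)^3$, and put
$$n=C(\log K)^2(\log\log K)^6.$$
Then there is a symmetric open neighborhood $U\subseteq A^m$ of $1$ such that:
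\begin{enumerate}
\item $G|U$ is a restriction of a locally compact group $\Gamma$ generated by $U$.
\item For each $k\ge1$ there is a symmetric open neighborhood $V$ of $1$ such that $V^k$ is defined and contained in $U$, and $A$ is covered by at most $(k\log K)^n$ translates $aV$ with $a\in A$.
\item $U$ contains a compact normal subgroup $N$ of $\Gamma$, and $\Gamma/N$ is a Lie group of dimension at most $n$. For $g,h\in U$ the commutator $[g,h]=ghg^{-1}h^{-1}$ is defined in $G$, lies in $U$, and is the same in $\Gamma$. The $j$-fold commutators of elements of $U$ approach $N$ uniformly as $j\to\infty$.
\end{enumerate}
\end{thm}

\noindent
A fixed number of products is enough if we accept a larger exponent.

\begin{thm}\label{fixed}
If $A$ is a $K$-approximate neighborhood and $A^{100}$ is defined, then the same conclusions hold with $U\subseteq A^6$ and $n=C(\log K)^4(\log\log K)^{18}$.
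\end{thm}

\noindent
Every small compact symmetric neighborhood of $1$ is $K$-approximate for some $K$, so Theorem~\ref{fixed} contains the theorem of \cite{DG}. We do use that theorem in the proof. For discrete $G$, part (3) makes $\Gamma$ finite-by-nilpotent. Likewise, a finite $K$-approximate subgroup of any group is covered by $\exp((\log K)^{2+o(1)})$ cosets of a finite-by-nilpotent subgroup.

The exponent $2$ in Theorem~\ref{main} is best possible:

\begin{prop}\label{sharp}
The group $\C^j\rtimes \mathrm U(j)$ has a $25^j$-approximate neighborhood $A$ such that, whenever $U$ satisfies \textup{(1)} and \textup{(3)} for some $n$, and $1\in V$, $V^2\subseteq U$, at least $3^{j(j-1)/2}$ left translates of $V$ are needed to cover $A$.
\end{prop}

\noindent
This example uses (3). We do not know whether (1) and (2) alone can be had with a polynomial number of translates for fixed $k$, nor whether the exponent $4$ in Theorem~\ref{fixed} can be lowered to $2$.

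\medskip\noindent
We know of no earlier uniform version of \cite{DG}. The closest results concern the structure of approximate groups. Breuillard, Green and Tao \cite{BGT} treat finite sets in local groups, and Carolino \cite{Car} treats neighborhoods in locally compact groups, both without effective bounds; see also Zamora \cite{Zam}. Quasipolynomial bounds for finite sets in local groups are proved in \cite{Q}. Jing and Tran \cite{JT}, who credit such a result to Gupta, have announced and sketched quasipolynomial Lie models in unimodular groups, starting from a Gleason metric that costs $\exp(O(\log^9K))$ translates. Here there is no ambient group and no unimodularity assumption. Section~\ref{S:chart} follows an idea from the sketch in \cite{JT}, but no result of that announcement is assumed.

\section{Haar measure and charts}

\noindent
Implied constants are absolute, and $d=\log K$. By associativity, $g_1\cdots g_k$ is defined as soon as $g_1\cdots g_{k-1}$ and $g_2\cdots g_k$ are defined and $(g_1\cdots g_{k-1},g_k)\in\Omega$. A map $\iota$ from a set $H\subseteq G$ to a group is {\em multiplicative\/} if $\iota(gh)=\iota(g)\iota(h)$ whenever $g,h,gh\in H$.

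Let $A$ be a $K$-approximate neighborhood with $A^m$ defined, $m\ge100$. By \cite{DG}, a small open neighborhood $W$ of $1$ carries the left Haar measure of a locally compact group. Move this measure to the open sets $gW$, for $g\in A^{m/3}$. The transition maps are left translations by elements of $WW^{-1}$, so the measures glue to a Radon measure $\mu$ that is left invariant within $A^{m/3}$. In particular $\mu(A^j)\le K^{j-1}\mu(A)$ for $j\le m/10$. Uniqueness of Haar measure, applied near $1$, gives $\mu(Eg)=\Delta(g)\mu(E)$ for $E,g$ within $A^{m/10}$. The function $\Delta$ is continuous and multiplicative, and $K^{-1}\le\Delta\le K$ on $A$. We write $T_gf(x)=f(g^{-1}x)$.

A {\em chart of dimension $n$\/} consists of a compact symmetric neighborhood $D$ of $1$ with $D\times D\subseteq\Omega$ and a continuous map $Z:D\to\R^n$ with $Z(g^{-1})=-Z(g)$, subject to the following condition, in which $|g|$ is the euclidean norm of $Z(g)$:
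\begin{equation}\label{chart}
|g|,|h|\le1\ \Longrightarrow\ gh\in D\ \text{ and }\ \|Z(gh)-Z(g)-Z(h)\|\le|g||h|.
\end{equation}
Put $D_r=\{g\in D:|g|\le r\}$. For $r\le1$ the set $\{g\in D:|g|<r\}$ is open in $G$, since $gD_1\subseteq D$ for each of its points. Induction with $1+|gh|\le(1+|g|)(1+|h|)$ shows that if $s=\sum|g_i|\le1/2$, then $g_1\cdots g_k$ is defined and
\begin{equation}\label{prod}
\Big\|Z(g_1\cdots g_k)-\sum Z(g_i)\Big\|\le e^s-1-s\le s^2.
\end{equation}
Applying \eqref{chart} to $h=g(g^{-1}h)$ and to $gh=[g,h](hg)$ gives
\begin{align}
|g^{-1}h|&\le2\|Z(g)-Z(h)\| &&(g,h\in D_{1/3}),\label{lip}\\
|[g,h]|&\le3|g||h| &&(g,h\in D_{1/10}).\label{comm}
\end{align}
Thus $N:=D_0$ is a compact subgroup normalized by $D_{1/10}$.

Theorem~\ref{main} will follow from two propositions.

\begin{prop}\label{exist}
Under the hypotheses of Theorem~\ref{main} there is a chart of dimension $O(d^2\log^6d)$, with $D\subseteq A^{m/10}$, such that $A$ is a union of $\exp(O(d^2\log^7d))$ sets $B$ with $B^{-1}B\subseteq D_{1/3}$.
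\end{prop}

\begin{prop}\label{glob}
There is an absolute $c>0$ such that, for any chart of dimension $n\ge1$, the set $D_r$ with $r=cn^{-4}$ has an injective multiplicative map into a group.
\end{prop}

\noindent
For Proposition~\ref{exist} we may assume that $K$ is large. We may also assume $\Delta=1$. Indeed, restrict $G$ to the interior of $A^{m/10}$ and give $\R\times G$ the product
$$(s,g)(t,h)=(s+\Delta(g)t,\,gh).$$
The measure $\Delta(g)^{-1}ds\,d\mu(g)$ is invariant on both sides. The set
$$\{(s,a):a\in A,\ |s|\le\Delta(a)^{1/2}\}$$
is a $K^7$-approximate neighborhood: its square has $|s|\le2K^{3/2}$, and its translate by $(t,x)$, $x\in X$, has fibers of radius at least $K^{-7/2}$ about $t$. A chart for this set restricts on $\{0\}\times G$ to one for $A$.

In the next two sections, then, $K$ is large, $\mu(A)=1$, and $\mu$ is invariant on both sides and hence under inversion. Put
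$$l=\lceil3\log_2d\rceil,\qquad R_0=500\,l^3.$$
Everything in those sections takes place in $A^{O(R_0)}$, where the hypothesis on $m$ lets us compute as in a group.

\section{An entropy argument}

\begin{prop}\label{vectors}
There are real unit vectors $\phi,\psi\in L^2(A^{R_0})$ such that
$$\Sigma=\{s\in A:\ip{\psi}{T_s\phi}\ge0.9\}$$
has measure at least $K^{-3R_0}$.
\end{prop}

\noindent
The proof balances a sum against a fiber, in the spirit of the fibring inequality of \cite{GGMT} and the entropy Balog--Szemer\'edi--Gowers lemma of \cite{Tao}. For abelian groups, entropy methods have given nearly polynomial bounds in work of Raghavan \cite{Rag}.

Consider random points $x_1,\dots,x_k$ up to left translation; that is, consider the joint law of the increments $x_1^{-1}x_i$, $i\ge2$. Write $H(x_1,\dots,x_k)$ for its differential entropy. By invariance of $\mu$, this is symmetric in the points, and is unchanged if one point is multiplied on the right by a constant. Our laws have compact support and a density of finite entropy. This property passes to marginals, to almost all conditional laws, and to conditionally independent couplings, so the chain rule applies freely.

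A {\em triangle of radius $R$\/} is such a triple $(x,z,y)$ with $x^{-1}z\in A$ and $x^{-1}y,\,z^{-1}y\in A^R$. It has three nonnegative invariants:
\begin{align*}
b&=-H(x,z),\\
I_x&=H(x,z)+H(x,y)-H(x,z,y),\\
I_z&=H(x,z)+H(z,y)-H(x,z,y).
\end{align*}
Here $I_x$ is the mutual information of $x^{-1}z$ and $x^{-1}y$, and similarly for $I_z$. For $p,q>0$ let
$$\gamma_R(p,q)=\inf\,(b+pI_x+qI_z)$$
over all triangles of radius $R$. This is symmetric and nondecreasing in $p,q$. Taking $x^{-1}z$ and $x^{-1}y$ independent and uniform on $A$ gives $\gamma_2(p,p)\le pd$.

\begin{lemma}\label{moves}
For each triangle of radius $R$ there is an $\eps\ge0$ such that, for all $p\ge1$ and $q,s>0$,
\begin{align}
\gamma_R(p,q)+\gamma_{R+3}(\tfrac s2,\tfrac s2)&\le2b+2pI_x+s(I_x+I_z)+(q-s)\eps+d,\label{move1}\\
\gamma_{R+1}(p,p)&\le b+p(I_x+I_z-\eps).\label{move2}
\end{align}
\end{lemma}

\begin{proof}
Let $z'$ be a copy of $z$, conditionally independent of it over $(x,y)$. Then $H(x,y,z,z')=2H(x,z,y)-H(x,y)$. By submodularity the numbers
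\begin{align*}
J&=2H(x,z)-H(x,z,z'),\\
\eps&=H(x,z,z')+H(y,z,z')-H(z,z')-H(x,y,z,z')
\end{align*}
are nonnegative.

First condition $(x,z,y)$ on the value of $z^{-1}z'$. We get triangles of radius $R$. Their first invariant has average $H(z,z')-H(x,z,z')$, their third has average $\eps$, and their second has average at most
$$H(x,z,z')+H(x,y)-H(x,y,z,z')=2I_x-J.$$

Next consider $(z,z',y)$. Its mutual informations at $z$ and at $z'$ both equal
$$H(z,z')+H(z,y)-H(y,z,z')=I_x+I_z-J-\eps.$$
As $z^{-1}z'\in A^2$, there is $\xi\in X$, a measurable function of $z^{-1}z'$, with $z^{-1}z'\in\xi A$. Conditioned on $\xi$, the triple $(z\xi,z',y)$ is a triangle of radius $R+3$. Its first invariant has average at most $-H(z,z')+d$. The two informations do not increase on average, because in each case $\xi$ is a function of one of the two variables.

The two average first invariants sum to at most $2b+J+d$. Adding the informations with their weights, and using $J\le pJ$, gives \eqref{move1}.

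Finally resample $x$ over $(z,z')$, independently of $y$, and call the result $x^*$. The triangle $(x^*,z,y)$ has radius $R+1$ and the same $b$. Submodularity and the symmetry between $z$ and $z'$ give
$$H(x,y,z,z')+\eps=H(x^*,y,z,z')\le2H(x^*,z,y)-H(x^*,y).$$
So the two informations of this triangle sum to at most
$$2H(x,z)+H(z,y)-H(x,y,z,z')-\eps=I_x+I_z-\eps,$$
which proves \eqref{move2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vectors}]
For $j\ge0$ put
$$f_j=\min_{2\le R\le R_0}\big(\gamma_R(2^j,2^j)+dR\big).$$
This sequence is nondecreasing, and $0\le f_j\le(2^j+2)d$. Choose $k$ with $l\le2^k<2l$. We claim that if $j\ge1$ and $f_j\le(R_0-3)d$, then
\begin{equation}\label{concave}
\sum_{i=1}^k2^{-i}(f_{j+i}-f_{j+i-1})\le f_j-f_{j-1}+2^{k+3}d.
\end{equation}

Take a minimizing $R$, so $R\le R_0-3$. Take a triangle of radius $R$ with
$$b+2^j(I_x+I_z)+dR\le f_j+d,$$
and by symmetry assume $I_x\le I_z$. By \eqref{move2} we have $2^j\eps\le2d$. Put
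$$g_i=\gamma_R(2^{j+k+1}-2^{j+i},\,2^{j+i})+dR\qquad(0\le i\le k).$$
Then \eqref{move1} with $p=s=2^j$ and $q=2^{j+k+1}-2^j$ gives
$$g_0+f_{j-1}\le2f_j+(2^{k+2}+2)d.$$
Taking $s=q$ in \eqref{move1} and minimizing over all triangles gives
$$\gamma_R(p,q)+\gamma_{R+3}(q/2,q/2)\le2\gamma_R(p+q/2,\,q/2)+d.$$
Hence $g_i+f_{j+i-1}\le2g_{i-1}+4d$ for $1\le i\le k$. Multiply this by $2^{-i}$, sum over $i$, and use $g_k\ge f_{j+k}$. We get
$$f_{j-1}+\sum_{i=1}^k2^{-i}f_{j+i-1}+2^{-k}f_{j+k}\le2f_j+2^{k+3}d,$$
which rearranges to \eqref{concave}.

Suppose $1\le M<l$ and $f_M\le(R_0-3)d$. Summing \eqref{concave} over $j\le M$ gives
$$\sum_{i=1}^k2^{-i}(f_{M+i}-f_i)\le f_M+M2^{k+3}d.$$
The left side is at least $\frac12f_{M+1}+(\frac12-2^{-k})f_M-(k+2)d$. Therefore
$$f_{M+1}\le(1+2/l)f_M+40l^2d.$$
Since $f_1\le4d$, induction gives $f_M\le e^2(4+40l^3)d\le(R_0-3)d$ for all $M\le l$.

Thus some triangle of radius $R_0$ has $b\le R_0d$ and $I_x+I_z\le R_0/d^2\le1/100$. Let $\psi^2$ and $\phi^2$, with $\psi,\phi\ge0$, be the densities of $x^{-1}y$ and $z^{-1}y$. Let $\alpha_s$ be the density of $x^{-1}y$ given $s=x^{-1}z$. Writing $\KL$ for relative entropy,
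$$I_x=\E\KL(\alpha_s\|\psi^2),\qquad I_z=\E\KL(\alpha_s\|T_s\phi^2).$$
Since $\|\sqrt\alpha-\sqrt\beta\|_2^2\le\KL(\alpha\|\beta)$, we get $\E\|\psi-T_s\phi\|^2\le1/50$. So $s\in\Sigma$ with probability at least $1/2$. Then $-b\le\log2+\frac12\log\mu(\Sigma)$, and the proposition follows.
\end{proof}

\section{Constructing a chart}\label{S:chart}

\noindent
Following the outline of Jing and Tran \cite{JT}, we find a vector $v$ that is a weighted average of translates of $\phi$, and take matrix coefficients on the leading eigenspaces of the weighted covariance operator. Lemma~\ref{cover} ensures that this stays within our bound.

Put $R=R_0$ and $p=10^5Rd$, so $p=O(d\log^3d)$ and $p$ is large. Integrals are over $Q=A^{100R}$, which satisfies $\mu(Q)\le e^{p/100}\mu(\Sigma)$. The elements $g,h$ range over $A^{20R}$. Write $\phi_x=T_x\phi$ and
$$\omega(t)=\max(e^{pt}-e^{0.8p},\,0).$$

\begin{lemma}\label{center}
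There are a unit vector $v\in L^2(A^{3R})$ and numbers $W>0$ and $\lambda\in[0.8,1]$ with the following properties, where $v_g=T_gv$ and $t_g(x)=\ip{v_g}{\phi_x}$. The set $\{t_g>0.75\}$ lies in $gA^{2R}$, and
$$\int\omega(t_g)=W,\qquad\int\omega(t_g(x))\phi_x\,dx=\lambda Wv_g,\qquad\int e^{pt_g}\le(1+e^{-p/20})W.$$
\end{lemma}

\begin{proof}
Let $F(t)=\int_0^t\omega$. The functional $\Phi(v)=\int F(\ip v{\phi_x})\,dx$ is weakly continuous on the unit ball of $L^2(A^{3R})$, since $\{\phi_x:x\in Q\}$ is compact. Take a maximizer $v$. Then $\Phi(v)\ge\Phi(\psi)\ge e^{0.88p}\mu(\Sigma)$, and $\|v\|=1$.

If $\ip v{\phi_x}$ and $\ip v{\phi_y}$ both exceed $0.75$, then $\ip{\phi_x}{\phi_y}>0$, so $x^{-1}y\in A^{2R}$. Choose such an $x$, necessarily in $A^{4R}$, and replace $v$ by the restriction of $T_{x^{-1}}v$ to $A^{3R}$. This does not decrease $\Phi$, and now $\{t_1>0.75\}\subseteq A^{2R}$.

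The vector $\int\omega(t_1(x))\phi_x\,dx$ therefore lies in $L^2(A^{3R})$. It is the gradient of $\Phi$ at $v$, so it equals $\lambda Wv$ for some $\lambda$, where $W=\int\omega(t_1)$. Pairing with $v$ gives $0.8\le\lambda\le1$. Also $W\ge\Phi(v)$, so $e^{0.8p}\mu(Q)\le e^{-p/20}W$. The assertions for general $g$ follow by translation.
\end{proof}

\begin{lemma}\label{cover}
The set $A$ is a union of $p^{O(p)}$ sets on each of which $\|v_g-v_h\|\le p^{-15}$.
\end{lemma}

\begin{proof}
Let $\nu_g$ and $\tilde\nu_g$ be the probability measures on $Q$ with densities proportional to $\omega(t_g)$ and $e^{pt_g}$. By Lemma~\ref{center},
$$\KL(\nu_g\|\tilde\nu_h)\le p\lambda\ip{v_g-v_h}{v_g}+e^{-p/20}\le\tfrac p2\|v_g-v_h\|^2+e^{-p/20}.$$
Let $p^{-16}\le r\le1$. Suppose the vectors $v_{g_i}$ lie within $2r$ of $v_h$ and are more than $r$ apart. Put $k=\lceil20/r^2\rceil$, and let $E_i$ be the set of $k$-tuples from $Q$ for which the average of $\phi_x$ is within $0.4r$ of $\lambda v_{g_i}$. The $E_i$ are disjoint, and $\nu_{g_i}^{\otimes k}(E_i)\ge1/2$ by Chebyshev's inequality. Hence
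$$\tfrac12\log\frac1{\tilde\nu_h^{\otimes k}(E_i)}-\log2\le k\KL(\nu_{g_i}\|\tilde\nu_h)\le43p,$$
so there are at most $e^{90p}$ indices $i$. Start with $r=1$ and halve $r$ a total of $O(\log p)$ times.
\end{proof}

\begin{lemma}\label{frame}
There are orthonormal $e_1,\dots,e_k\in L^2(A^{3R})$, with $k\le16p$, such that the projection $P$ onto their span has the following property. If $\xi=v_g-v$ has norm at most $p^{-3}$, then
$$\|\xi\|\le4\sqrt p\,\|P\xi\|,\qquad\Big(\sum_i\|(1-P)T_ge_i\|^2\Big)^{1/2}\le1200p^3\|\xi\|.$$
\end{lemma}

\begin{proof}
Let $\sigma(t)=e^{pt}\chi(t)$, where $\chi$ is $0$ below $0.75$, is $1$ above $0.8$, and is linear in between. Then
\begin{align*}
|\omega(s)-\omega(t)|&\le p|s-t|(\sigma(s)+\sigma(t)),\\
|\sigma(s)-\sigma(t)|&\le2p|s-t|(e^{ps}+e^{pt}).
\end{align*}
The positive operator
$$S_g=\frac p{\lambda W}\int\sigma(t_g(x))\,\phi_x\otimes\phi_x\,dx$$
has trace at most $2p$. Write $S=S_1$. The two inequalities give, respectively,
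$$\|\xi\|^2=\frac1{\lambda W}\int(\omega(t_g)-\omega(t_1))(t_g-t_1)\le\ip{(S_g+S)\xi}\xi$$
and the Hilbert--Schmidt bound $\|S_g-S\|_{\mathrm{HS}}\le6p^2\|\xi\|$.

At most $16p$ eigenvalues of $S$ are $\ge1/8$. So $[1/8,1/4]$ contains an open interval of length $1/(200p)$ free of eigenvalues. Let the $e_i$ be the eigenvectors above this gap, with eigenvalues $\lambda_i$. Then
$$\|\xi\|^2\le2\ip{S\xi}\xi+\tfrac6p\|\xi\|^2\le4p\|P\xi\|^2+(\tfrac12+\tfrac6p)\|\xi\|^2,$$
which gives the first estimate. By translation, $S_gT_ge_i=\lambda_iT_ge_i$. Hence
$$\|(1-P)T_ge_i\|\le200p\|(\lambda_i-S)T_ge_i\|=200p\|(S_g-S)T_ge_i\|.$$
Summing the squares gives the second estimate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Put $e_0=v$, and define
$$\ell(g)^2=\sum_{i=0}^k\|T_ge_i-e_i\|^2,\qquad Y(g)=\big(\ip{T_ge_i-e_i}{e_j}\big)_{0\le i,j\le k}.$$
Matrices carry the Hilbert--Schmidt norm. The function $\ell\ge0$ is continuous, symmetric and subadditive, and $\ell(g)<1$ forces $g\in A^{6R}$. We have $\|Y(g)\|\le2\ell(g)$. By Lemma~\ref{frame}, $\ell(g)\le p^4\|Y(g)\|$ whenever $\ell(g)\le p^{-3}$. The entries of $Y(gh)-Y(g)-Y(h)$ are $\ip{T_he_i-e_i}{T_{g^{-1}}e_j-e_j}$, so
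$$\|Y(gh)-Y(g)-Y(h)\|\le\ell(g)\ell(h).$$
In particular $\|Y(g)+Y(g^{-1})\|\le\ell(g)^2$. Now set
$$D=\{g\in A^{6R}:\ell(g)\le p^{-5}\},\qquad Z(g)=\tfrac12p^{10}\big(Y(g)-Y(g^{-1})\big).$$
On $D$ we obtain $\frac12p^6\ell(g)\le|g|\le2p^{10}\ell(g)$. If $g,h\in D_1$, then $\ell(gh)\le4p^{-6}$, so $gh\in D$, and the defect in \eqref{chart} is at most $p^{10}\ell(g)\ell(h)\le|g||h|$. So we have a chart, of dimension $(k+1)^2=O(p^2)$.

Translate one of the sets of Lemma~\ref{cover} on the left so that it contains $1$. For its elements $g$, Lemma~\ref{frame} puts the tuple $(T_ge_i)_{i\ge1}$ within $1200p^{-12}$ of $(PT_ge_i)_{i\ge1}$. The latter lies in a ball of radius $\sqrt k$ in $\R^{k^2}$. Cut that ball into $p^{O(p^2)}$ pieces of diameter at most $p^{-12}$. If $g,h$ give the same piece, then $\ell(g^{-1}h)\le p^{-11}$, and so $g^{-1}h\in D_{1/3}$. This uses $p^{O(p^2)}$ sets in all.
\end{proof}

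\section{The Lie part of a chart}

\noindent
In this section and the next we fix a chart of dimension $n\ge1$. We use the following theorem of \'Swierczkowski \cite{Sw}, in the discrete form recalled in \cite[\S3]{DG}. A morphism of local groups is {\em strong\/} if a product exists whenever the product of the images does.

\begin{thm}\label{Sw}
Let $L$ be a simply connected topological group with $H_2(L)=0$. Let $O_1,O_2,O_3$ be symmetric open neighborhoods of $1$ in $L$ with $O_1^2\subseteq O_2$ and $O_2^2\subseteq O_3$. Assume that $O_1$ is connected and that loops in $O_1^2$ contract in $O_2$. If $\theta$ is a surjective strong morphism from a discrete local group to $L|O_3$, then $\theta^{-1}(O_1)$ has an injective multiplicative map into a group.
\end{thm}

\noindent
Every simply connected Lie group has $H_2=0$, by the theorems of Cartan and Hurewicz.

\begin{lemma}\label{base}
For every $\rho>0$ below an absolute constant, there are a subspace $F_0\subseteq\R^n$ and a symmetric set $H_0\subseteq D_\rho$ such that:
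\begin{enumerate}
\item $H_0H_0\cap D_\rho\subseteq H_0$, and $D_\delta\subseteq H_0$ for some $\delta>0$;
\item $Z(H_0)$ lies within $4\rho^2$ of $F_0$, and each point of $F_0$ of norm at most $0.9\rho$ lies within $\rho^2$ of $Z(H_0)$;
\item $H_0$ has an injective multiplicative map into a group.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict $G$ to $\{g\in D:|g|<1/10\}$ and let $\bar G$ be the quotient by $N$. By \eqref{chart} and \eqref{lip}, $Z$ induces an injective map on $\bar G$. By compactness the sets $\{|g|<\delta\}$ form a neighborhood base at $1$ in $\bar G$. Since $|g^2|\ge1.9|g|$, there are no small subgroups. By Goldbring's theorem \cite[\S8]{Gold}, $\bar G$ agrees near $1$ with a Lie group $L$, which we take simply connected. Let $\mathfrak l$ be its Lie algebra.

For small $X\in\mathfrak l$ the vectors $a_j=Z(\exp2^{-j}X)$ satisfy $\|a_j-2a_{j+1}\|\le\|a_{j+1}\|^2$ and $\|a_{j+1}\|\le\|a_j\|/1.9$. Hence
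$$\zeta(X)=\lim_j2^jZ(\exp2^{-j}X)$$
exists locally uniformly on $\mathfrak l$, and $\|\zeta(X)-Z(\exp X)\|\le|\exp X|^2$ near $0$. Passing to the limit in \eqref{chart} shows that $\zeta$ is additive. So it is linear, and it is injective by the last inequality. Identify $\mathfrak l$ with $F_0=\zeta(\mathfrak l)$. Passing to the limit in \eqref{comm} gives $\|[X,Y]\|\le3\|X\|\|Y\|$.

There is thus a small absolute $c_0$ such that on the ball of radius $10c_0$ the Campbell--Hausdorff series $X*Y$ converges, equals $X+Y+O(\|X\|\|Y\|)$, and satisfies $\exp X\exp Y=\exp(X*Y)$. On the ball of radius $c_0$ the map $\exp$ is a local diffeomorphism. It is also injective there (compare \cite{LT}). Indeed, if $\exp X=\exp Y$, then $W=(-X)*Y$ has $e^{\operatorname{ad}W}=1$ and $\|\operatorname{ad}W\|<1$, so $W$ is central. Connected normal Lie subgroups of $L$ are simply connected \cite[\S3.18]{Var}, so $\exp W=1$ forces $W=0$.

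For $\|X\|\le c_0$ let $E(X)=(\exp2^{-j}X)^{2^j}$, with $j$ large and the power computed in $\bar G$. By \eqref{prod} this is defined, and
\begin{equation}\label{E}
\|Z(E(X))-X\|\le\|X\|^2.
\end{equation}
If $X$ and $X'$ are close enough, uniformly in $X$, then
$$E(X)^{-1}E(X')=\exp(-X)\exp X'.$$
To see this, note that the elements $w_i=\exp(-i2^{-j}X)\exp(i2^{-j}X')$, for $0\le i\le2^j$, stay near $1$. So the recursion $w_{i+1}=\exp(-2^{-j}X)\,w_i\exp(2^{-j}X')$ holds in $\bar G$ as well as in $L$. Applying this along a fine dyadic subdivision of the path $t\mapsto X*tY$ gives
$$E(X*Y)=E(X)E(Y)\qquad(\|X\|,\|Y\|\le c_0/3).$$
Together with \eqref{E}, this shows that $E$ is injective on the ball of radius $c_0/3$.

Let $G_1$ consist of the $g$ whose class in $\bar G$ is $E(X)$ with $\|X\|<c_0/3$, with the restricted product and the discrete topology. Let $O_1,O_2,O_3$ be the images under $\exp$ of the open balls of radii $c_0/27$, $c_0/9$, $c_0/3$. Then $\theta(g)=\exp X$ is a surjective strong morphism $G_1\to L|O_3$, and Theorem~\ref{Sw} applies. Put $H_0=G_1\cap D_\rho$. By \eqref{E} its elements have $\|X\|\le2\rho$, so $H_0\subseteq\theta^{-1}(O_1)$. All three assertions follow.
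\end{proof}

\section{Adjoining the discrete directions}

\noindent
We now enlarge $H_0$ by repeatedly adjoining a nearly shortest missing element. This device goes back to Bieberbach and is used in \cite{BGT} and \cite{JT}. What we need is a way to do it without losing any radius, however many steps it takes.

Fix a large absolute constant $\kappa$ and then a small one $c_1$, and put
$$\tau=c_1n^{-2},\qquad\eps=\kappa(n+1)\tau,\qquad\rho=10^{-12}\tau.$$
Then $\eps^2\le\tau\le\eps$, and $n\eps$ is as small as we please. Implied constants will not depend on $\kappa$ or $c_1$. Rescale by setting $z(g)=Z(g)/\rho$, $\|g\|=\|z(g)\|$ and $B(r)=D_{r\rho}$. By \eqref{prod}, if $\sum\|g_i\|\le10^6$, then $g_1\cdots g_k$ is defined and
\begin{equation}\label{add}
\Big\|z(g_1\cdots g_k)-\sum z(g_i)\Big\|\le\tau.
\end{equation}
We use this constantly. The same notation applies in $G\times\Gamma$, for any group $\Gamma$, with $z(g,\gamma)=z(g)$. The next definition and lemma apply there too.

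A {\em flat\/} is a symmetric set $H\subseteq B(1)$ with $1\in H$ and $HH\cap B(1)\subseteq H$, together with a subspace $F\subseteq\R^n$, of dimension $k$ say, such that:
\begin{enumerate}
\item[(F1)] each $w\in F$ with $\|w\|\le0.9-k/(10n)$ is within $\kappa(k+1)\tau$ of $z(H)$;
\item[(F2)] $\|\pi z(h)\|\le1/10$ for $h\in H$, where $\pi$ is the orthogonal projection onto $F^\perp$.
\end{enumerate}
The radius in (F1) is at least $0.8$, and the error is at most $\eps$. By Lemma~\ref{base}, $(H_0,F_0)$ is a flat. Let $H^+$ be the set of elements of $B(100)$ that are products of at most $300$ elements of $H$.

\begin{lemma}\label{extend}
Let $(H,F)$ be a flat.
\begin{enumerate}
\item $\pi z(h)=O(\eps)$ for $h\in H^+$. If $h\in H$ and $\|h\|=O(\eps)$, then $\pi z(h)=O(\tau)$.
\item $H^+\cap B(1)=H$ and $H^+H^+\cap B(100)\subseteq H^+$. Each element of $H^+$ has the form $k^{200}e$ with $k,e\in H$ and $\|e\|=O(\eps)$.
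\item Every multiplicative map on $H$ extends to one on $H^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\alpha=\sup_{h\in H}\|\pi z(h)\|$. Given $h\in H$, use (F1) to choose $k\in H$ with $z(k)$ within $\eps$ of $\frac12(1-\pi)z(h)$. Then $k^{-1}h$, $e=k^{-2}h$ and $e^2$ lie in $B(1)$, and hence in $H$. So $\|\pi z(h)\|\le\alpha/2+O(\eps)$. This gives $\alpha=O(\eps)$ and the first assertion. It also shows that every element of $H$ is a product of two elements of $H\cap B(0.6)$. If $\|h\|=O(\eps)$, then $h^j\in H$ for some $j$ of order $1/\eps$. Therefore $\|\pi z(h)\|\le(\alpha+\tau)/j=O(\tau)$.

(2) We first show that a product $x\in B(1)$ of at most $1000$ elements of $H$ lies in $H$. Write $x=h_1\cdots h_s$ with $s\le2000$ and $h_j\in H\cap B(0.6)$. Put $x_j=h_1\cdots h_j$ and $M=10^5$. Choose $k_j\in H$ with $z(k_j)=z(x_j)/M+O(\eps)$ and $k_0=1$. For $0\le i\le M$,
$$z(k_{j+1}^{-i}k_j^i)=-\tfrac iMz(h_{j+1})+O(\eps).$$
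Since $\|k_j\|\le0.1$, induction on $i$ shows that $k_{j+1}^{-i}k_j^i\in H$. The elements $e_j=k_j^{-M}x_j$ have norm $O(\eps)$ and satisfy
$$e_{j+1}=(k_{j+1}^{-M}k_j^M)\,e_j\,h_{j+1},$$
so they lie in $H$ by induction on $j$. Finally $k_s^{M/2}$ and $k_s^{M/2}e_s$ lie in $H$, and so does their product $x$.

Now let $x\in B(100)$ be a product of at most $600$ elements of $H$. Choose $k\in H$ with $z(k)=z(x)/200+O(\eps)$. Then $k^{-200}x$ has norm $O(\eps)$ and lies in $H$ by what we just proved. This gives (2).

(3) The graph $\hat H$ of the map is a flat in the product with the target group. The set $\hat H^+$ projects onto $H^+$. By (2), two of its points with the same projection differ by a point of $\hat H$ lying over $1$, so they are equal. Thus $\hat H^+$ is the graph of a map on $H^+$, which is multiplicative by (2).
\end{proof}

\noindent
Say that $x\in B(30)$ {\em normalizes\/} $H$ if $xHx^{-1}$ and $x^{-1}Hx$ lie in $H^+$. The form $k^{200}e$ shows that $x^{\pm1}$ then conjugates $H^+\cap B(99)$ into $H^+$. So the normalizing elements are closed under products within $B(30)$, and they include $H^+\cap B(30)$. For such elements write $x\equiv y$ if $x^{-1}y\in H^+$. This is an equivalence relation, and it respects inverses and products within $B(30)$.

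\begin{lemma}\label{adjoin}
Let $H$ be a flat in $G$ that has a multiplicative map with trivial kernel. If $u\in B(\tau)$ normalizes $H$, then $H\cup\{u\}$ lies in a flat that also has such a map.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group with generators $\iota(h)$, $h\in H$, and the relations that make $\iota$ multiplicative. By hypothesis $\iota$ has trivial kernel. Extend $\iota$ to $H^+$. The maps $h\mapsto\iota(u^{\pm1}hu^{\mp1})$ are multiplicative on $H$, so they induce endomorphisms of $\Gamma$. These are mutually inverse on the generating set $\iota(H\cap B(0.6))$. We may therefore form $\tilde\Gamma=\Gamma\rtimes\langle t\rangle$, with $t$ of infinite order and $t\iota(h)t^{-1}=\iota(uhu^{-1})$.

We work in $G\times\tilde\Gamma$. There $\hat u=(u,t)$ normalizes the graph $\hat H$ of $\iota$ on $H$. The {\em degree\/} of a point is its exponent of $t$.

Put $g_0=1$ and $g_{j+1}=\hat ug_jh_j$. Here $h_j\in\hat H$ has norm $O(\eps)$ and is chosen by (F1) so that $\|(1-\pi)z(g_{j+1})\|\le2\eps$. Stop at the first $M$ with $\|g_M\|>10$, and put $M=\infty$ if there is none. Set $g_{-j}=g_j^{-1}$. Each $g_j$ normalizes $\hat H$ and has degree $j$. Induction gives first $\hat ug_j\equiv g_j\hat u$, and then
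$$g_ig_j\equiv g_{i+j}\qquad(|i|,|j|,|i+j|\le M).$$
Both orthogonal components of $z(g_{i+j}^{-1}g_ig_j)$ are $O(\eps)$. So by Lemma~\ref{extend} the function $q(j)=\pi z(g_j)$ satisfies
$$q(i+j)=q(i)+q(j)+O(\tau),\qquad q(1)=O(\tau).$$
It follows that $q(j)=ja+O(\tau)$ for a vector $a\in F^\perp$ of norm $O(\tau)$. Indeed, if $M=\infty$, then $q$ is bounded, and $2q(j)=q(2j)+O(\tau)$ lets us take $a=0$. If $M<\infty$, take $a=q(M)/M$ and $\eta(j)=q(j)-ja$. For $0\le j\le M/2$ we have $2\eta(j)=\eta(2j)+O(\tau)$ and $\eta(M-j)=-\eta(j)+O(\tau)$. Hence $\max\|\eta\|\le\frac12\max\|\eta\|+O(\tau)$.

Define
$$\hat H'=B(1)\cap\bigcup_{|j|\le M}g_j\hat H^+,\qquad F'=F+\R a.$$
If $M<\infty$, then $M\|a\|\ge9$, while a point of $B(1)\cap g_j\hat H^+$ forces $|j|\|a\|\le1+O(\eps)$. So only indices $|j|\le M/2$ occur. In either case $\hat H'$ is therefore symmetric and closed under products within $B(1)$. It contains $\hat H$ and $\hat u$, and satisfies (F2) for $F'$.

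If $a=0$, then (F1) is inherited from $\hat H$. Otherwise let $k=\dim F$, and let $w=w_0+sa$, with $w_0\in F$, have norm at most $0.9-(k+1)/(10n)$. Let $j$ be an integer nearest to $s$. Since $2\eps\le1/(10n)$, there is $h\in\hat H$ with $z(h)$ within $\kappa(k+1)\tau$ of $w_0-(1-\pi)z(g_j)$. Then
$$\|z(g_jh)-w\|\le\kappa(k+1)\tau+O(\tau)\le\kappa(k+2)\tau,$$
as $\kappa$ is large. So $\hat H'$ is a flat, and so is its projection $H'$ to $G$.

The set $\Lambda=\{\gamma:(1,\gamma)\in\hat H'\}$ is a subgroup of $\tilde\Gamma$. It is normalized by $t$ and by $\iota(H)$, so it is normal. Modulo $\Lambda$, the set $\hat H'$ is the graph of a multiplicative map $H'\to\tilde\Gamma/\Lambda$. If $g$ is in its kernel, then $(g,1)\in\hat H'$. This point has degree $0$, so it lies in $\hat H^+\cap B(1)=\hat H$. Hence $g=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glob}]
Start with $H=H_0$. As long as $B(\tau)\not\subseteq H$, the infimum of the norm on $B(\tau)\setminus H$ is positive, since $D_\delta\subseteq H$. Choose $u$ in this set with norm less than twice the infimum. For $h\in H$, \eqref{comm} gives
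$$\|[u^{\pm1},h]\|\le3\rho\|u\|<\|u\|/2.$$
So these commutators lie in $H$, and $u$ normalizes $H$. Enlarge $H$ by Lemma~\ref{adjoin}.

The elements $u_1,u_2,\dots$ chosen in this way satisfy $u_i^{-1}u_j\notin D_\delta$ for $i<j$. By compactness of $B(\tau)$ the process stops. The last flat contains $B(\tau)$ and has a multiplicative map with trivial kernel. This map is injective on $B(\tau)=D_{\rho\tau}$, and $\rho\tau=10^{-12}c_1^2n^{-4}$.
\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the chart of Proposition~\ref{exist}, of dimension $n'$. Take $r$ and $\iota$ from Proposition~\ref{glob}, and put $U=\{g\in D:|g|<r/8\}$. Then $U^4\subseteq D_r$. Let $\Gamma$ be the group generated by $\iota(U)$.

Conjugation by each element of $U$ is continuous at $1$. So the images of the small neighborhoods of $1$ form a base at $1$ for a group topology on $\Gamma$. Since $\iota$ is injective, this topology is Hausdorff and $\iota|_U$ is an open embedding. Thus $\Gamma$ is locally compact. For $g,h\in U$, injectivity on $D_r$ shows that $\iota(g)\iota(h)\in\iota(U)$ exactly when $gh\in U$. This proves (1).

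Commutators of elements of $U$ are computed inside $D_r$, and \eqref{comm} gives $|[g,h]|\le\frac12\min(|g|,|h|)$ on $U$. The sets $D_s$ shrink to $N$ as $s\to0$. Also $\Gamma/N$ is locally isomorphic to the Lie group $L$ in the proof of Lemma~\ref{base}, which has dimension at most $n'$. This proves (3).

For (2) put $V=\{g\in D:|g|<r/(16k)\}$. Then $V^k\subseteq U$ by \eqref{prod}. Let $B$ be one of the sets in Proposition~\ref{exist}, and fix $b\in B$. Cut $Z(b^{-1}B)$ into $O(k/r)^{n'}$ pieces of diameter less than $r/(32k)$. By \eqref{lip}, each corresponding piece of $B$ lies in $aV$ for any of its points $a$. The total number of pieces is at most $(kd)^{O(d^2\log^6d)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
We use the sampling argument of Croot and Sisask \cite{CS}, with the choice of exponent due to Sanders \cite{San}. Let $m=\lceil C'\log^3d\rceil$ with $C'$ a large absolute constant. Norms are taken in $L^d(\mu)$. Let $f=1_{A^2}$, and let $\bar f$ be the average of $T_af$ over $a\in A$. Then $\bar f=1$ on $A$ and $\bar f$ vanishes off $A^3$. In particular $\|f\|\le e\|\bar f\|$.

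By the Marcinkiewicz--Zygmund inequality there is $j=O(dm^2)$ such that the set $\mathcal L$ of $j$-tuples from $A$ with
$$\Big\|\frac1j\sum_iT_{a_i}f-\bar f\Big\|\le\frac{\|\bar f\|}{4m}$$
has measure at least $\frac12\mu(A)^j$. Put
$$B=\{g\in A^2:\|T_g\bar f-\bar f\|\le\|\bar f\|/(2m)\},$$
a compact symmetric neighborhood of $1$. At most $2K^j$ of the diagonal translates $g\mathcal L$, $g\in A$, can be disjoint. If $g\mathcal L$ meets $h\mathcal L$, then $h^{-1}g\in B$. So $2K^j$ translates of $B$ cover $A$. Since $B^2\subseteq A^4\subseteq X^3A$, the set $B$ is a $K'$-approximate neighborhood with $K'=2K^{j+3}$. Here $\log K'=O(d^2\log^6d)$.

Any $g\in A^8$ with $\|T_g\bar f-\bar f\|<\|\bar f\|$ lies in $A^6$. By induction, therefore, $B^m$ is defined and contained in $A^6$. For large $C'$ we have $m\ge C(\log\log K')^3$. Apply Theorem~\ref{main} to $B$, with $2k$ in place of $k$, and then replace $V$ by $V^2$ so that the translates can be centered in $A$. The bounds follow from $(\log K')^2(\log\log K')^6=O(d^4\log^{18}d)$.
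\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $A$ consist of the motions that move $0$ by at most $1$. A ball of radius $2$ in $\C^j$ is covered by $25^j$ unit balls centered in it, so $A$ is $25^j$-approximate.

The group is connected, so the compact subgroup $N$, being normalized by $U$, is normal in it. Its set of fixed points is nonempty and invariant, so $N$ is trivial. Let $g\in U$ have linear part $R$. The commutator of $g$ with translation by $y$ is translation by $(R-1)y$. So (3) forces $(R-1)^i\to0$, and all eigenvalues of $R$ have argument in $(-\pi/3,\pi/3)$. For $g\in V$ this applies to both $g$ and $g^2$, so the arguments lie in $(-\pi/6,\pi/6)$.

On that range, doubling all the arguments multiplies Weyl's density $\prod_{a<b}|e^{i\theta_a}-e^{i\theta_b}|^2$ by at least $3^{j(j-1)/2}$. So the linear parts of $V$ lie in a subset of $\mathrm U(j)$ of Haar probability at most $3^{-j(j-1)/2}$. The linear parts of $A$ fill $\mathrm U(j)$, and the bound follows.
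\end{proof}

\begin{thebibliography}{99}

\bibitem{BGT} E. Breuillard, B. Green, T. Tao, {\em The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem{Car} P. K. Carolino, {\em The structure of locally compact approximate groups}, Ph.D. thesis, UCLA, 2015.

\bibitem{CS} E. Croot, O. Sisask, {\em A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.

\bibitem{DG} L. van den Dries, I. Goldbring, {\em Globalizing locally compact local groups}, arXiv:1003.0963.

\bibitem{Gold} I. Goldbring, {\em Hilbert's fifth problem for local groups}, Ann. of Math. 172 (2010), 1269--1314.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners, T. Tao, {\em On a conjecture of Marton}, Ann. of Math. 201 (2025), 515--549.

\bibitem{JT} Y. Jing, C.-M. Tran, {\em Convex models and quantitative structures of approximate groups}, arXiv:2612.50744.

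\bibitem{LT} M. Lazard, J. Tits, {\em Domaines d'injectivit\'e de l'application exponentielle}, Topology 4 (1966), 315--322.

\bibitem{Olv} P. J. Olver, {\em Non-associative local Lie groups}, J. Lie Theory 6 (1996), 23--51.

\bibitem{Q} {\em The quantitative structure of approximate groups}, preprint, arXiv:2612.19666.

\bibitem{Rag} R. Raghavan, {\em Improved bounds for the Freiman--Ruzsa theorem}, preprint, 2025.

\bibitem{San} T. Sanders, {\em On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012), 627--655.

\bibitem{Sw} S. \'Swierczkowski, {\em Cohomology of local group extensions}, Trans. Amer. Math. Soc. 128 (1967), 291--320.

\bibitem{Tao} T. Tao, {\em Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010), 603--639.

\bibitem{Var} V. S. Varadarajan, {\em Lie Groups, Lie Algebras, and Their Representations}, Springer, 1984.

\bibitem{Zam} S. Zamora, {\em Convergence of symmetries: nilpotency, dimension, and perfectness}, arXiv:2608.30990.

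\end{thebibliography}

\end{document}
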